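# A sharp connectivity transition for thick points of log-correlated Gaussian fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal T_\gamma$ be the set of $\gamma$-thick points of the log-correlated Gaussian field on $\mathbb R^d$, $d\ge2$. We prove that there is a constant $\gamma_c(d)$ such that, almost surely, $\mathcal T_\gamma$ is path-connected when $|\gamma|\le\gamma_c(d)$ and totally disconnected when $|\gamma|>\gamma_c(d)$. We show that $\gamma_c(d)>0$ if and only if $d\ge3$, and that $\gamma_c(d)\sim\sqrt{2d}$. Percolation of thick points was previously known only in sufficiently high dimensions. As consequences, Chen's steep points of the Gaussian free field undergo the same transition, and the set-to-set distance exponent of Liouville first passage percolation is negative for large $\xi$ in every dimension $d\ge3$.

## 1. Introduction

Let $h$ be the centred Gaussian distribution on $\mathbb R^d$, modulo constants, with covariance $\log(1/|x-y|)$. For $d=2$ this is the Gaussian free field. Fix the additive constant, and let $h_t(x)$ be the average of $h$ over the sphere of radius $e^{-t}$ about $x$. The set of $\gamma$-thick points is
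$$\mathcal T_\gamma=\Big\{x:\lim_{t\to\infty}h_t(x)/t=\gamma\Big\}.$$

The size of these sets is well understood: $\dim_H\mathcal T_\gamma=d-\gamma^2/2$ for $|\gamma|\le\sqrt{2d}$ [HMP, CH]. Chen [C1, C2] extended this theory to free fields in all dimensions, with the aim of describing their landscape. Much less is known about whether the high points of the landscape are isolated peaks or form connected ridges. The best previous results are the following.

* Aru, Papon and Powell [APP] proved, using $\mathrm{CLE}_4$, that for $d=2$ the set $\mathcal T_\gamma$ is totally disconnected for every $\gamma\ne0$.
* Ding, Gwynne and Zhuang [DGZ] proved that for each $\gamma>0$ and all sufficiently large $d$, the larger set $\{\liminf h_t/t\ge\gamma\}$ contains an unbounded path and crosses every box. They expect the dimension required by their method to be very large. They also expect the result to hold for $\mathcal T_\gamma$ itself.

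To my knowledge, it was not known whether thick points percolate in dimension three, whether $\mathcal T_\gamma$ with $\gamma\neq0$ contains a path in any dimension, or whether there is a sharp transition. We settle these questions.

**Theorem 1 (sharp transition).** For each $d\ge2$ there is a constant $\gamma_c=\gamma_c(d)\in[0,\sqrt{2(d-1)}]$ such that almost surely the following hold for all $\gamma$ simultaneously.

(a) Let $|\gamma|\le\gamma_c$. For all continuous $P:\mathbb R\to\mathbb R^d$ and $\varepsilon:\mathbb R\to(0,\infty)$, there is a continuous $\widetilde P:\mathbb R\to\mathcal T_\gamma$ with $|\widetilde P(s)-P(s)|\le\varepsilon(s)$ for all $s$. Moreover $h_t(\widetilde P(s))/t\to\gamma$ locally uniformly in $s$. In particular, $\mathcal T_\gamma$ contains unbounded paths, and $\mathcal T_\gamma\cap U$ is dense in $U$ and path-connected for every connected open set $U$.

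(b) If $\gamma>\gamma_c$, then $\{\limsup h_t/t\ge\gamma\}$ and $\{\liminf h_t/t\le-\gamma\}$ are totally disconnected. In particular, so are $\mathcal T_\gamma$ and $\mathcal T_{-\gamma}$.

**Theorem 2 (critical dimension).** $\gamma_c(d)>0$ if and only if $d\ge3$.

**Theorem 3 (high dimensions).** $\gamma_c(d)/\sqrt{2d}\to1$ as $d\to\infty$.

Our proofs use neither [APP] nor [DGZ], so they also give new proofs of the two results above.

### Two consequences

Let $\theta$ be the free field on $\mathbb R^d$, $d\ge3$, with covariance $(I-\Delta)^{-1}$. Let $\bar\theta_r$ be its renormalised spherical average as in [C2], and let $G(r)=\operatorname{Var}\bar\theta_r(x)$. Chen calls $x\in[-1,1]^d$ an *$f$-steep point* if
$$\lim_{r\to0}\ \int_1^r f(s)\,\mathrm d\bar\theta_s(x)\Big/\int_1^r f(s)^2\,\mathrm dG(s)=\sqrt{2d}.$$
The natural weights are $f=c/\sqrt G$ with $c\ne0$ [C2, §4.2].

**Corollary 4.** For these weights, the set of $f$-steep points is almost surely path-connected if $|c|\sqrt{2d(d-2)}\le\gamma_c(d)$, and totally disconnected otherwise.

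Next, for $\xi>0$ and disjoint compact sets $K_1,K_2$ with nonempty interiors, let $D_t(K_1,K_2)$ be the infimum of $\int_Pe^{\xi h_t}\,\mathrm ds$ over piecewise smooth paths $P$ from $K_1$ to $K_2$.

**Corollary 5.** Write $D_t(K_1,K_2)=e^{-(1-\xi\widetilde Q_t)t}$. For every $\eta>0$, with probability tending to one,
$$-\gamma_c-\eta\le\widetilde Q_t\le-\gamma_c+d/\xi+\eta .$$

Thus the set-to-set exponent (in the sense of any limit point) is negative for all $d\ge3$ and $\xi>d/\gamma_c(d)$. This phase does not occur for $d=2$ [DGS], and was known to occur only for sufficiently large $d$ [DGZ, CZ].

### Method

We define $\gamma_c$ as the growth rate of the highest level at which the regularised field crosses an annulus. There are three main steps.

1. We couple two copies of the field so that their sum grows linearly outside a sparse fractal set of defects. Space is then covered by three sets: the defects, and a high set for each copy. When $d\ge3$, Lebesgue's covering theorem forces one of the three to cross (Section 4).
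2. We glue crossings without planarity. Gaussian isoperimetry produces a crossing with prescribed ends, at the price of a Cameron–Martin perturbation. Such a perturbation cannot be large along a whole curve, so the ends can be reattached at the next scale with negligible loss (Section 5).
3. Using both high and low crossings, we steer a path to have exact thickness (Section 6).

The induction in Lemma 3.1 is modelled on fractal percolation [CCD]. Trading a shift of a Gaussian field for sparse independent noise is an idea found in [Se], and hierarchical bridges appear in [DGRS]. Section 7 adapts Subag's Hessian ascent for spin glasses [Su]. For fields defined pointwise, positivity of the critical level in $d\ge3$ was proved by other methods in [DPR, DRRV].

## 2. Preliminaries

Constants $c,C$ may depend on $d$, except in Section 7. "W.h.p." means with probability tending to one. A path is a continuous map on a compact interval, often identified with its image. Every point of a path of diameter at least $r$ lies on a subpath of diameter exactly $r$.

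We use three standard facts about continuous centred Gaussian fields [AT, L].

* **(G1)** (Dudley, Borell–TIS.) Let $(F_a)$ be indexed by a subset of the unit ball of $\mathbb R^p$, with $\mathbb E(F_a-F_b)^2\le C_0|a-b|^\alpha$ and $\mathbb EF_a^2\le\sigma^2$. Then $\mathbb P(\sup|F|>C+u)\le2e^{-u^2/2\sigma^2}$, where $C=C(p,C_0,\alpha)$.
* **(G2)** (Concentration.) If a functional $F$ changes by at most $\sigma\|\varphi\|$ under every Cameron–Martin shift $\varphi$, then $F-\mathbb EF$ is $\sigma^2$-subgaussian.
* **(G3)** (Isoperimetry.) If $\mathbb P(A)\ge e^{-s}$ and $\mathcal K$ is the Cameron–Martin unit ball, then $\mathbb P(A+\sqrt{8s}\,\mathcal K)\ge1-e^{-s}$.

### The white noise decomposition

Fix a smooth radial $\rho\ge0$ supported in $B(0,1/2)$ with $\int\rho^2=1$. Let $W$ be white noise on $\mathbb R^d\times\mathbb R$, and set
$$X_{s,t}(x)=\int_{\mathbb R^d\times(s,t)}e^{ud/2}\rho(e^u(x-y))\,W(\mathrm dy,\mathrm du),\qquad X_t=X_{0,t}.$$
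We take jointly continuous versions. The law of these fields is invariant under isometries, under a change of sign, and under the scaling $X_{s,t}(x)\mapsto X_{a+s,a+t}(e^{-a}x)$. The variable $X_{s,t}(x)$ has variance $t-s$ and depends only on the noise in $B(x,e^{-s}/2)\times(s,t)$. Also
$$\mathbb E(X_{s,t}(x)-X_{s,t}(y))^2\le C\int_s^t\min(1,e^{2u}|x-y|^2)\,\mathrm du\le C\log(1+e^{2t}|x-y|^2).\tag{2.1}$$
Shifting $W$ by $\varphi\in L^2$ adds to $X_{s,t}$ a function $\varphi_{s,t}$. By Cauchy–Schwarz,
$$|\varphi_{s,t}(x)|\le\sqrt{t-s}\;\|\varphi\|_{L^2(B(x,e^{-s}/2)\times\mathbb R)}.\tag{2.2}$$

We may realise $h$ as $X_\infty+g$, where $g$ is a smooth function of polynomial growth made from the scales $u<0$ [DRSV, §4.1].

Call a centred Gaussian field $F_t(x)$, $t\ge0$, *negligible* if it has bounded variance and, for some $\alpha>0$,
$$\mathbb E(F_t(x)-F_{t'}(x'))^2\le C\Delta^\alpha\quad\text{whenever }\Delta:=e^t|x-x'|+|t-t'|\le1 .$$
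A negligible field is almost surely $o(t)$, locally uniformly in $x$. This follows from (G1) on the $O(e^{dn})$ cells that cover a bounded set times $[n,n+1]$, and Borel–Cantelli.

The next lemma is of a standard kind; compare [CH, Am].

**Lemma 2.1.** Let $\mu$ be the uniform measure on the unit sphere or a centred isotropic Gaussian measure. Put $h^\mu_t(x)=\int h(x+e^{-t}y)\mu(\mathrm dy)$. Almost surely $h_t^\mu-X_t=o(t)$, locally uniformly.

*Proof.* The contribution of $g$ is locally bounded. The remaining difference has variance
$$c\int_0^\infty\!\!\int|\hat\rho(\zeta)|^2\,\big|\hat\mu(e^{u-t}\zeta)-\mathbf 1_{u<t}\big|^2\,\mathrm d\zeta\,\mathrm du .$$
The function $\hat\mu$ is Lipschitz, equals $1$ at $0$, and is $O(|\zeta|^{-1/2})$. So the inner integral is at most $Ce^{-|u-t|}$. For an increment, the corresponding inner integral is also at most $Ce^{2(u-t)}\Delta^2$, unless $u$ lies between $t$ and $t'$. Hence the difference is negligible, with $\alpha=2/3$. ∎

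We therefore prove Theorem 1 with $X_t$ in place of $h_t$.

**Lemma 2.2.** Let $\mathcal R_n$ be the event that, for all $x\in B(0,n)$,

(a) $|X_t(x)-X_t(y)|\le n^{3/5}$ whenever $0\le t\le n$ and $|x-y|\le n^3e^{-t}$;

(b) $|X_{s,t}(x)|\le n^{3/5}(1+t-s)^{1/2}$ whenever $-n\le s\le t\le2n$.

Then $\mathbb P(\mathcal R_n)\ge1-\exp(-n^{1.1})$ for large $n$.

*Proof.* Cover the parameters by $e^{Cn}$ cells of size $1$ in the scale variables and $e^{-2n}$ in the space variables. By (2.1), the variance in (a) is $O(\log n)$. By (G1), the total failure probability is at most $e^{Cn}\exp(-cn^{6/5}/\log n)$. ∎

In the same way, (G1) shows that for every $\eta>0$, w.h.p.,
$$|X_n|\le(\sqrt{2d}+\eta)n\ \text{ on a fixed ball},\qquad |X_n|\le(\sqrt{2(d-1)}+\eta)n\ \text{ on a fixed sphere}.\tag{2.3}$$

### Cubes and crossings

A *$t$-cube* is a closed cube of the grid whose cubes have diameter $e^{-t}$, one of them being centred at $0$. We write $z_Q$ for the centre of $Q$. Two cubes are *adjacent* if they intersect.

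An open set $U$ *crosses at $(z,r)$* if it contains a path from $\bar B(z,r)$ to $\partial B(z,2r)$. This depends only on $U\cap\bar B(z,2r)$. If $U$ contains a path of diameter at least $4e^{-t}$, then $U$ crosses at $(z_Q,e^{-t})$ for every $t$-cube $Q$ met by that path.

**Lemma 2.3.** There is $q=q(d)\in(0,1/2)$ such that the following holds for all large $n$ and all $0\le t\le n$. Suppose that each $t$-cube is *bad* with probability at most $q$, independently for any family of cubes whose centres are pairwise at least $1000e^{-t}$ apart. Let $B$ be a ball of radius $n$. Then, with probability at least $1-e^{-n}$, every connected union of bad cubes that meets $B$ has diameter less than $n^2e^{-t}$.

*Proof.* Otherwise there is a connected family of $k=\lceil n^2\rceil$ bad cubes meeting $B$. There are at most $e^{Cn}C^k$ such families, and each contains $k/C$ cubes with independent states. The probability is at most $e^{Cn}(Cq^{1/C})^k$. Take $q$ small. ∎

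If "bad" means that an open set $U$ crosses at $(z_Q,e^{-t})$, the conclusion implies that $U$ contains no path of diameter $n^2e^{-t}$ meeting $B$.

**Lemma 2.4.** There is a finite set $\mathcal Z\subset\mathbb R^d$ with the following property. If at most $d$ open sets cover $\mathbb R^d$, then one of them crosses at $(z,1)$ for some $z\in\mathcal Z$.

*Proof.* Lebesgue's covering theorem [HW] says that if finitely many open sets cover a $d$-cube and no point lies in more than $d$ of them, then one of them meets two opposite faces. Apply it to a finite subcover of $[0,4]^d$ by components of the given sets. One component then contains a path of diameter at least $4$ starting in the cube. Take for $\mathcal Z$ a $1$-net of the cube. ∎

## 3. The critical value and the disconnected phase

For real $n>0$, define
$$L_n=\sup\{\ell:\{X_n>\ell\}\text{ crosses at }(0,1)\},\qquad \gamma_c=\liminf_{n\to\infty}\mathbb EL_n/n .$$
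By (2.2) and (G2),
$$\mathbb P(|L_n-\mathbb EL_n|>u)\le2e^{-u^2/2n}.\tag{3.1}$$
Lemma 2.4, applied to $\{X_n>-1\}$ and $\{-X_n>-1\}$, gives $\mathbb P(L_n\ge-1)\ge1/(2|\mathcal Z|)$. Also $L_n\le\max_{\partial B(0,2)}X_n$. With (3.1) and (2.3), this gives $0\le\gamma_c\le\sqrt{2(d-1)}$.

**Lemma 3.1.** Let $q'\in(0,q]$, and let $n$ be large in terms of $d$ and $q'$. Let $O_0,O_1,\dots$ be random open sets such that the sets $e^{jn}O_j$ are i.i.d. Assume that the restrictions of $O_0$ to sets at mutual distance at least $10$ are independent. Let $O_0^+$ be the open $2n^2e^{-n}$-neighbourhood of $O_0$. If
$$\sup_z\mathbb P\big(O_0^+\text{ crosses at }(z,1)\big)\le q'/2,$$
then $\sup_z\mathbb P\big(\bigcup_{j\ge0}O_j\text{ crosses at }(z,1)\big)\le q'$.

*Proof.* Paths are compact, so it suffices to prove the bound for each $U_J=\bigcup_{j<J}O_j$. We use induction, starting from $U_0=\emptyset$.

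Write $U_{J+1}=O_0\cup V$, where $V=\bigcup_{1\le j\le J}O_j$ has the law of $e^{-n}U_J$. Apply Lemma 2.3 with $t=n$. With probability at least $1-e^{-n}$, the set $V$ contains no path of diameter $n^2e^{-n}$ meeting $B(z,n)$.

On this event, consider a crossing at $(z,1)$ in $U_{J+1}$. Each of its points lies on a subpath of diameter $n^2e^{-n}$, and this subpath must meet $O_0$. So the crossing lies in $O_0^+$. The crossing probability is thus at most $q'/2+e^{-n}\le q'$. ∎

**Proposition 3.2.** $L_t/t\to\gamma_c$ in probability, and Theorem 1(b) holds.

*Proof.* Let $\gamma>\gamma_c$. Choose a large $n$ with $\mathbb EL_n\le(\gamma+\gamma_c)n/2$, and put
$$O_j=\{X_{jn,(j+1)n}>\gamma n\}.$$
On $\mathcal R_n$ we have $O_0^+\cap\bar B(0,2)\subset\{X_n>\gamma n-n^{3/5}\}$. By (3.1), Lemma 3.1 applies with $q'=q$.

Since $\{X_{Jn}>\gamma Jn\}\subset\bigcup_jO_j$, we get $\mathbb P(L_{Jn}>\gamma Jn)\le q$ for all $J$. By Lemma 2.2(b), $L_t-L_{n\lfloor t/n\rfloor}=o(t)$ in probability. Hence (3.1) gives $\limsup\mathbb EL_t/t\le\gamma$. Letting $\gamma\downarrow\gamma_c$ proves the convergence.

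Now let $S=\{x:\limsup X_t(x)/t>\gamma\}$. Almost surely $\mathcal R_k$ holds for all large integers $k$, so the limsup can be computed along multiples of $n$. Therefore $S\subset V_J:=\bigcup_{j\ge J}O_j$ for every $J$.

By scaling, Lemma 2.3 and Borel–Cantelli, for all large $J$ the set $V_J$ contains no path of diameter $(Jn)^2e^{-Jn}$ meeting $B(0,Jn)$. Two points in a connected subset of $S$ are joined by a path in each of the open sets $V_J$, so they coincide. Applying this to all rational $\gamma>\gamma_c$, and to $\pm X$, proves Theorem 1(b). ∎

We record a consequence. For fixed $R,r,\eta>0$, w.h.p. as $t\to\infty$,
$$\text{every path in }B(0,R)\text{ of diameter}\ge r\text{ has a point where }X_t\le(\gamma_c+\eta)t.\tag{3.2}$$
Indeed, fix $s\ge0$ with $4e^{-s}\le r$, and write $X_t=X_s+X_{s,t}$. The first term is bounded on the ball. Apply Proposition 3.2 to the second term at each of the finitely many $s$-cubes meeting the ball.

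## 4. Positivity of $\gamma_c$ for $d\ge3$

Put $q'=\min(q,1/(2|\mathcal Z|))$, and fix $n\ge1$ large enough for Lemma 3.1. For each $j\ge0$ and each $jn$-cube $Q$, let
$$e_Q=|Q|^{-1/2}\mathbf 1_{Q\times(jn,jn+1)},\qquad Z_Q=W(e_Q).$$
The $e_Q$ are orthonormal. So the $Z_Q$ are independent standard Gaussians, independent of $W^\perp=W-\sum_QZ_Qe_Q$.

Let $p$ be the standard Gaussian density and let $\epsilon>0$. Using independent extra randomness for each $Q$, put
$$Z'_Q=2\epsilon-Z_Q\quad\text{with conditional probability }\min\{1,\,p(2\epsilon-Z_Q)/p(Z_Q)\}.$$
Otherwise put $Z_Q'=Z_Q$ and call $Q$ a *defect*.

On the event that $Q$ is not a defect, $Z_Q$ has density $\min\{p(z),p(2\epsilon-z)\}$, which is invariant under $z\mapsto2\epsilon-z$. Hence the $Z'_Q$ are independent standard Gaussians, independent of $W^\perp$. Each cube is a defect with probability $\mathbb P(|Z_Q|<\epsilon)\le\epsilon$.

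It follows that $W'=-W^\perp+\sum_QZ'_Qe_Q$ is a white noise, and
$$W+W'=\sum_Q(Z_Q+Z'_Q)e_Q .$$
Let $X'$ be the field built from $W'$. Let $O_j$ be the open $e^{-jn}$-neighbourhood of the defective $jn$-cubes, and let $O=\bigcup_jO_j$. If $x\notin O$, then every cube contributing to $X_{Jn}(x)+X'_{Jn}(x)$ has $Z_Q+Z_Q'=2\epsilon$. Therefore
$$X_{Jn}(x)+X'_{Jn}(x)=2\epsilon bJ\quad(x\notin O),\qquad b=d^{d/4}\|\rho\|_1\int_0^1e^{-ud/2}\,\mathrm du>0 .$$

Fix $\epsilon$ so small that $O_0^+$ meets any given ball of radius $2$ with probability at most $q'/2$. By Lemma 3.1, $O$ crosses at any given $(z,1)$ with probability at most $q'$.

The three open sets
$$O,\qquad\{X_{Jn}>\epsilon bJ-1\},\qquad\{X'_{Jn}>\epsilon bJ-1\}$$
cover $\mathbb R^d$. Since $d\ge3$, Lemma 2.4 gives
$$1\le|\mathcal Z|\big(q'+2\,\mathbb P(L_{Jn}\ge\epsilon bJ-1)\big).$$
So $\mathbb P(L_{Jn}\ge\epsilon bJ-1)\ge1/(4|\mathcal Z|)$ for every $J$. By Proposition 3.2, $\gamma_c\ge\epsilon b/n>0$. ∎

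## 5. Gluing near-optimal crossings

In this section $d\ge2$.

**Proposition 5.1.** Fix $\epsilon>0$. For large $N$ there are events $E(Q)$, indexed by $0$-cubes, and on $E(Q)$ a point $p(Q)\in\bar B(z_Q,2)$, with the following properties.

1. $E(Q)$ depends only on the noise in $B(z_Q,400)\times\mathbb R$.
2. $\mathbb P(E(Q))\to1$ as $N\to\infty$, uniformly in $Q$.
3. If $Q,Q'$ are equal or adjacent and $E(Q)\cap E(Q')$ occurs, then $p(Q)$ and $p(Q')$ are joined by a path in $B(z_Q,300)\cap\{X_N\ge(\gamma_c-\epsilon)N\}$.

Fix an integer $J\ge2$, to be chosen in terms of $\epsilon$. Put $m=N/J$ and $\delta=1/(9J+4)$. All limits in this section are as $m\to\infty$ with $J$ fixed, so $N^{3/5}=o(\delta m)$. For integers $0\le i\le l$, write
$$Y_{i,l}=X_{im,lm}-\gamma_c(l-i)m .$$
A path is *$s$-high* if $Y_{0,l}\ge-s\delta m$ on it for all $0\le l\le J$.

We first show that a near-optimal crossing is high at all intermediate scales.

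**Lemma 5.2.** W.h.p. there is a $3$-high path $P\subset\bar B(0,2)$ of diameter at least $1$ which contains two points $x_0,y_0$, with $|x_0-y_0|\ge1/2$, at which $Y_{0,1}\le\delta m$.

*Proof.* By Proposition 3.2, w.h.p. there is a crossing $P$ at $(0,1)$ on which $Y_{0,J}\ge-\delta m$.

For $1\le l<J$, call an $lm$-cube $Q$ bad if $\{Y_{l,J}>\delta m\}$ crosses at $(z_Q,e^{-lm})$. By Proposition 3.2 this has probability $o(1)$. By Lemma 2.3, w.h.p. every subpath of $P$ of diameter $N^2e^{-lm}$ contains a point where $Y_{l,J}\le\delta m$. At such a point $Y_{0,l}\ge-2\delta m$. On $\mathcal R_N$ it follows that $Y_{0,l}\ge-3\delta m$ on all of $P$.

To find $x_0$ and $y_0$, apply (3.2) with $t=m$ to the initial and final subpaths of $P$ of diameter $1/4$. ∎

**Definition.** An *$(\alpha,\beta,r)$-bridge* from $x$ to $y$ is a path $P\subset B(x,200)$ such that:

* $Y_{0,l}>-\alpha m$ on $P$ for all $0\le l\le J$;
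* $P$ has subpaths $P_x\subset B(x,e^{-m})$ and $P_y\subset B(y,e^{-m})$, each of diameter at least $re^{-m}$, on which $Y_{1,l}>-\beta m$ for all $1\le l\le J$.

The next two lemmas hold for large $m$, uniformly over $x,y$ with $1/5\le|x-y|\le12$.

**Lemma 5.3.** A $(4\delta,7\delta,m^{-2})$-bridge from $x$ to $y$ exists with probability at least $e^{-5dm}$.

*Proof.* Work on $\mathcal R_N$ and the event of Lemma 5.2. Take subpaths of $P$ through $x_0$ and $y_0$ of diameter $m^{-1}e^{-m}$. On them $Y_{0,1}\le2\delta m$, and hence $Y_{1,l}\ge-5\delta m$ for $1\le l\le J$.

There are at most $Ce^{4dm}$ pairs of $2m$-cubes that can contain $(x_0,y_0)$. So there are deterministic $x_1,y_1$, with $1/3\le|x_1-y_1|\le5$, such that with probability at least $ce^{-4dm}$ a configuration as above exists with $|x_0-x_1|\le e^{-2m}$ and $|y_0-y_1|\le e^{-2m}$.

Apply a similarity sending $(x_1,y_1)$ to $(x,y)$. Its ratio $e^{-a}$ lies in $[1/25,36]$, so $|a|\le4$. The image path and subpaths satisfy the geometric conditions for a bridge with $r=m^{-2}$. By invariance, with probability at least $ce^{-4dm}$ there is such a path on which the lower bounds $-3\delta m$ and $-5\delta m$ hold with $X_{a+im,a+lm}$ in place of $X_{im,lm}$.

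By Lemma 2.2(b), translated to $x$, these two fields differ by at most $5N^{3/5}$ on $B(x,200)$, outside an event of probability $\exp(-N^{1.1})$. This proves the lemma. ∎

We now raise this probability close to one. The loss along the body of the bridge becomes large, but the loss at its ends stays small.

**Lemma 5.4.** There is $C_1=C_1(d)$ such that a $(C_1\sqrt J,8\delta,m^{-4})$-bridge from $x$ to $y$ exists with probability at least $1-e^{-5dm}$.

*Proof.* The event in Lemma 5.3 is an open condition on the Gaussian element $(X_{lm})_{1\le l\le J}$ of $C(\bar B(x,200))^J$. By (G3), with probability at least $1-e^{-5dm}$ we can write
$$Y_{i,l}=\widetilde Y_{i,l}+\varphi_{im,lm},\qquad\|\varphi\|_2^2\le40dm,$$
where the fields $\widetilde Y$ admit a $(4\delta,7\delta,m^{-2})$-bridge $P$. By (2.2), $|\varphi_{0,lm}|\le\sqrt{40dJ}\,m$. This gives the required bound on $P$.

It remains to shrink the ends. Put $u=m+4\log m$, so that $e^{-u}=m^{-4}e^{-m}$. The path $P_x$ has diameter at least $m^2e^{-u}$. It therefore contains at least $m^2/4$ points $w$ for which the balls $B(w,2e^{-u})$ are disjoint. For one of these points,
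$$\|\varphi\|^2_{L^2(B(w,2e^{-u})\times\mathbb R)}\le160d/m .$$
Replace $P_x$ by a subpath through $w$ of diameter $e^{-u}$. On this subpath, (2.2) gives for $2\le l\le J$
$$|\varphi_{m,lm}|\le|\varphi_{m,u}|+|\varphi_{u,lm}|\le\sqrt{160dm\log m}+\sqrt{160dJ}\le\delta m .$$
For $l=1$ there is nothing to check. Treat $P_y$ in the same way. ∎

*Proof of Proposition 5.1.* Call a $0$-cube $Q$ *nice* if a bridge as in Lemma 5.4 exists for every pair of $m$-cube centres $x,y\in B(z_Q,6)$ with $|x-y|\ge1/5$. There are at most $Ce^{2dm}$ such pairs, so $Q$ is nice w.h.p., uniformly in $Q$. Define nice $im$-cubes by scaling, using the fields $Y_{i+\cdot,\,i+\cdot}$ and multiplying all lengths by $e^{-im}$.

By Lemmas 2.2 and 2.3, w.h.p. all of the following hold:

* the $0$-cube centred at $0$ is nice;
* $\mathcal R_N$ occurs;
* for $1\le i\le J$, every path in $B(0,N)$ of diameter at least $N^2e^{-im}$ meets a nice $im$-cube.

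On this event we prove the following claim by downward induction on $i\in\{0,\dots,J\}$.

**Claim.** Let $z$ be the centre of a nice $im$-cube, with $|z|\le6i$. Let $K,K'\subset B(z,5e^{-im})$ be $(3+9i)$-high paths with $\operatorname{diam}K\ge e^{-im}$ and $\operatorname{diam}K'\ge m^{-4}e^{-im}$. Then $K$ and $K'$ are joined by a path in $B(z,300e^{-im})$ on which $Y_{0,J}\ge-(C_1\sqrt J+1)m$.

For $i=J$, use a straight segment. By $\mathcal R_N$, on this segment $Y_{0,J}\ge-(4+9J)\delta m=-m$.

Now let $i<J$. Choose $x'\in K'$ lying in a nice $(i+1)m$-cube, with centre $x$. Some point of $K$ is at distance at least $e^{-im}/2$ from $x'$. On a subpath of $K$ through that point of diameter $e^{-im}/4$, choose $y'$ lying in a nice $(i+1)m$-cube, with centre $y$. Then $x,y\in B(z,6e^{-im})$ and $|x-y|\ge e^{-im}/5$. So there is a rescaled bridge $P\subset B(z,206e^{-im})$ from $x$ to $y$.

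Comparing with $x'$ by $\mathcal R_N$, we have $Y_{0,i}\ge-(4+9i)\delta m\ge-m$ on $P$. Also $Y_{i,J}>-C_1\sqrt J\,m$ on $P$. So $P$ satisfies the bound in the Claim.

On the end $P_x\subset B(x,e^{-(i+1)m})$, comparison with $x'$ gives $Y_{0,l}\ge-(4+9i)\delta m$ for all $l\le i+1$. For $i+1<l\le J$, the bridge gives $Y_{i+1,l}>-8\delta m$. Hence $P_x$ is $(3+9(i+1))$-high.

Apply the Claim for $i+1$, at the centre $x$, to a subpath of $K'$ through $x'$ of diameter $e^{-(i+1)m}$ and to $P_x$. This joins $K'$ to $P$. Join $K$ to $P$ near $y$ in the same way. Concatenating these two connections with part of $P$ proves the Claim.

Choose $J$ with $(C_1\sqrt J+1)/J\le\epsilon$. Let $E(Q)$ be the event that:

* $\bar B(z_Q,2)$ contains a $3$-high path of diameter at least $1$;
* any two $3$-high paths of diameter at least $1$ in $B(z_Q,5)$ are joined by a path in $B(z_Q,300)\cap\{X_N\ge(\gamma_c-\epsilon)N\}$.

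Let $p(Q)$ be a point on a path as in the first condition. Property 1 is clear. Property 3 holds because $3$-high paths themselves lie in $\{X_N\ge(\gamma_c-\epsilon)N\}$. Property 2 follows from Lemma 5.2, the Claim for $i=0$, and translation invariance. ∎

## 6. Paths of exact thickness

Put
$$k_i=i^3,\quad N_i=k_{i+1}-k_i,\quad \Delta_i=X_{k_i,k_{i+1}},\quad w_i=k_i^2e^{-k_i},\quad A=\sqrt{2d}+1 .$$
Choose $\epsilon_i\to0$ so slowly that the events of Proposition 5.1, with parameters $(\epsilon_i,N_i)$, have probability tending to one.

Call a $k_i$-cube $Q$ *good* if the rescaled event $E(Q)$ holds for both $W$ and $-W$, and $|\Delta_i|\le AN_i$ on $B(z_Q,300e^{-k_i})$. A good cube has two marked points $p^+(Q)$ and $p^-(Q)$. For equal or adjacent good cubes $Q,Q'$ and $\sigma=\pm$, the points $p^\sigma(Q)$ and $p^\sigma(Q')$ are joined by a path in $B(z_Q,300e^{-k_i})$ on which
$$\sigma\Delta_i\ge(\gamma_c-\epsilon_i)N_i.\tag{6.1}$$

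Call the other cubes bad. By (2.3), Lemmas 2.2 and 2.3, and Borel–Cantelli, almost surely for all large $i$:

* $\mathcal R_{k_i}$ holds;
* every cluster of bad $k_i$-cubes meeting $B(0,k_i)$ has diameter less than $w_i$.

This event does not depend on $\gamma$, and the rest of the argument is deterministic. Fix $\gamma$ with $|\gamma|\le\gamma_c$, and let $F_i=X_{k_i}-\gamma k_i$ be the deviation from the target.

**Lemma 6.1.** For large $i$ and every path $P:I\to B(0,i)$, there is a path $P':I\to\mathbb R^d$ with $\|P'-P\|_\infty\le4w_i$ such that at every point $x$ of $P'$:

* $|\Delta_i(x)|\le AN_i$;
* if $|F_i(x)|\ge N_i$, then $-\operatorname{sgn}(F_i(x))\,\Delta_i(x)\ge(\gamma_c-\epsilon_i)N_i$.

*Proof.* We first move $P$ off the bad cubes. Slightly enlarge each bad cluster meeting $B(0,k_i)$, and add to it the bounded components of its complement. The resulting sets are nested or disjoint; keep the maximal ones. They are disjoint compact connected polyhedra of diameter less than $w_i$, with connected complements. Their boundaries are connected, because $\mathbb R^d$ is unicoherent: two closed connected sets covering it have connected intersection.

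Let $\Omega$ be the complement of the interiors of these polyhedra. Every point is within $w_i$ of $\Omega$. Any two points of $\Omega$ are joined in $\Omega$ within distance $w_i$ of the segment between them, by taking detours along the boundaries. Cut $P$ into pieces of diameter at most $w_i$, move the cut points into $\Omega$, and reconnect them. This gives a path $P''$ that meets only good cubes, with $\|P''-P\|_\infty\le3w_i$.

Next, partition $I$ at times $s_0<s_1<\cdots$ so that each piece of $P''$ has diameter less than the side of a $k_i$-cube. Choose cubes $Q_a\ni P''(s_a)$. Consecutive cubes are equal or adjacent. Put $\sigma_a=-\operatorname{sgn}F_i(z_{Q_a})$, with $\operatorname{sgn}0=1$.

On $[s_a,s_{a+1}]$, let $P'$ follow the path (6.1) from $p^{\sigma_a}(Q_a)$ to $p^{\sigma_a}(Q_{a+1})$, and then the segment to $p^{\sigma_{a+1}}(Q_{a+1})$. This piece stays in $B(z_{Q_a},300e^{-k_i})$. That gives the distance bound and the first property.

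On the same ball, $F_i$ varies by at most $k_i^{3/5}<N_i$. So if $|F_i(x)|\ge N_i$ at a point $x$ of the piece, then $\sigma_a=\sigma_{a+1}=-\operatorname{sgn}F_i(x)$. The segment is then trivial, and (6.1) gives the second property. ∎

*Proof of Theorem 1(a).* We may assume $\varepsilon\le1$. Choose large integers $i_1<i_2<\cdots$ such that
$$P([-\ell-1,\ell+1])\subset B(0,i_\ell-1),\qquad\sum_{i\ge i_\ell}4w_i\le\min_{[-\ell-1,\ell+1]}\varepsilon .$$
Let $\chi_\ell:\mathbb R\to[0,1]$ be continuous, equal to $1$ on $[-\ell,\ell]$, and supported in $[-\ell-1,\ell+1]$.

Start from $P_{i_1}=P$. For $i_\ell\le i<i_{\ell+1}$, apply Lemma 6.1 to $P_i$ on $[-\ell-1,\ell+1]$, and set $P_{i+1}=P_i+\chi_\ell\,(P_i'-P_i)$. The $P_i$ converge uniformly to a continuous $\widetilde P$ with $|\widetilde P-P|\le\varepsilon$ and $|\widetilde P-P_i|\le Cw_i$.

Fix $\ell$, and let $|s|\le\ell$ and $i\ge i_\ell$. Put $M_i=|F_i(P_i(s))|$ and $x=P_{i+1}(s)$. Then
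$$|F_i(x)|\le M_i+k_i^{3/5},\qquad F_{i+1}(x)-F_i(x)=\Delta_i(x)-\gamma N_i\in[-2AN_i,2AN_i].$$
If $|F_i(x)|\le2AN_i$, then $M_{i+1}\le4AN_i$. Otherwise $F_{i+1}(x)$ has the sign of $F_i(x)$, and Lemma 6.1 gives
$$M_{i+1}\le|F_i(x)|-(\gamma_c-\epsilon_i)N_i+|\gamma|N_i\le M_i+k_i^{3/5}+\epsilon_iN_i .$$
Consequently, uniformly in $|s|\le\ell$,
$$M_i\le M_{i_\ell}+4AN_i+\sum_{j<i}\big(k_j^{3/5}+\epsilon_jN_j\big)=o(k_i).$$
For $t\in[k_i,k_{i+1}]$, the event $\mathcal R_{k_i}$ now gives
$$|X_t(\widetilde P(s))-\gamma t|\le M_i+k_i^{3/5}+k_i^{3/5}(1+N_i)^{1/2}+|\gamma|N_i=o(t).$$
So $\widetilde P$ takes values in $\mathcal T_\gamma$, with the stated uniformity.

Finally, let $U$ be connected and open, and let $x,y\in\mathcal T_\gamma\cap U$. Take $P:\mathbb R\to U$ with limits $x$ and $y$ at $\mp\infty$. Take $\varepsilon(s)<\operatorname{dist}(P(s),U^c)$ with $\varepsilon(s)\to0$ as $|s|\to\infty$. Then $\widetilde P$ extends to a path from $x$ to $y$ in $\mathcal T_\gamma\cap U$. Density and the existence of unbounded paths are immediate. ∎

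*Proof of Theorem 2.* Section 4 treats $d\ge3$. If $\gamma_c(2)>0$, then Theorem 1(a) gives a path in $\mathcal T_0$ close to the horizontal axis and a path in $\mathcal T_{\gamma_c}$ close to the vertical axis. These paths must meet, but the two sets are disjoint. ∎

## 7. High dimensions: proof of Theorem 3

Only the lower bound remains. In this section $C$ denotes an absolute constant. Fix $a\in(0,1/2)$, define $\tau$ by $e^{-2\tau}=1-a^2$, and put $r=3/a$. Let $\phi_t=h_t^\mu$ with $\mu=N(0,I/d)$. We move a path, scale by scale, along directions in which the Hessian of $\phi_t$ is large.

**Step 1: a Taylor expansion.** Let $H_t(x)$ be the traceless part of $e^{-2t}\nabla^2\phi_t(x)$. For $|v|=1$, define $\mathcal E_t(x,v)$ by
$$\phi_{t+\tau}(x+ae^{-t}v)-\phi_t(x)=ae^{-t}\,v\cdot\nabla\phi_t(x)+\frac{a^2}2\,v^{\top}H_t(x)v+a^3\mathcal E_t(x,v).\tag{7.1}$$

Write frequencies as $\lambda\omega$, with $\lambda>0$ and $|\omega|=\sqrt d$. The spectral measure $\Pi$ of $h$ is $\mathrm d\lambda/\lambda$ times the uniform probability measure in $\omega$. Call the Fourier transform of a linear functional of $h$ its *symbol*. For a functional that ignores constants, the standard deviation is the $L^2(\Pi)$ norm of the symbol. A Cameron–Martin shift $\varphi\in L^2(\Pi)$ changes the functional by the inner product of $\varphi$ with the symbol.

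The symbol of $\phi_t(x)$ is $\exp(i\lambda\omega\cdot x-e^{-2t}\lambda^2/2)$. For unit vectors $v$ and traceless symmetric matrices $B$,
$$\mathbb E(\omega\cdot v)^{2j}\le(2j-1)!!,\qquad\mathbb E(\omega^{\top}B\omega)^2=\frac{2d}{d+2}\|B\|_F^2 .$$
Since $\int_0^\infty\lambda^3e^{-\lambda^2}\mathrm d\lambda=1/2$, the matrix $H_t(x)$ is $\sqrt{d/(d+2)}$ times a standard Gaussian vector in the space of traceless symmetric matrices. By Wigner's theorem, the spectral distribution of $H_t(x)/\sqrt{2d}$ tends to the semicircle law on $[-1,1]$.

At $t=0$, the left side of (7.1) has symbol
$$e^{i\lambda\omega\cdot x-\lambda^2/2}\big(e^{ia\lambda\,\omega\cdot v+a^2\lambda^2/2}-1\big).$$
The first two terms on the right of (7.1) are its Taylor terms of orders one and two in $a$. By Taylor's theorem, the symbol of $\mathcal E_0(x,v)$ is bounded by $C(1+|\omega\cdot v|)^3\,b(\lambda)$, where $b(\lambda)=\lambda^2e^{-\lambda^2/4}$. By scaling, for $\|B\|_F\le1$,
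$$\text{the symbols of }\mathcal E_t(x,v)\text{ and }\operatorname{tr}(BH_t(x))\text{ have }L^2(\mathrm d\omega)\text{ norm at most }Cb(e^{-t}\lambda).\tag{7.2}$$

The same formulas show that $\mathcal E_0(x,v)$ and $v^\top\partial_wH_0(x)v$, for $|v|=|w|=1$, have variance at most $C$ and are $C$-Lipschitz in $L^2(\mathbb P)$ as functions of $(x,v,w)$. Dudley's entropy bound, with suprema over $|x|\le r$ and unit $v,w$, gives
$$\mathbb E\sup|\mathcal E_0(x,v)|+\mathbb E\sup\|\partial_wH_0(x)\|_{\rm op}\le C\sqrt{d\log r}.\tag{7.3}$$

**Step 2: the available gain.** Let $\eta_1\ge\eta_2\ge\cdots$ denote eigenvalues. Put $j=\lceil\sqrt d\rceil$ and $\Lambda(H)=j^{-1}\sum_{l=3}^{j+2}\eta_l(H)$. The function $\Lambda$ is $1$-Lipschitz in operator norm. By the Hoffman–Wielandt inequality, it is $j^{-1/2}$-Lipschitz in Frobenius norm. Define
$$G_k(x)=\inf\big\{\Lambda(H_{k\tau}(y))+2a\,\mathcal E_{k\tau}(y,v):\ |y-x|\le re^{-k\tau},\ |v|=1\big\}.$$
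Its law does not depend on $k$ or $x$.

By Wigner's theorem and (G2), $\mathbb E\Lambda(H_0(0))\ge(1-o(1))\sqrt{2d}$ as $d\to\infty$. By (G2), minimising over a $1/d$-net of $\bar B(0,r)$ lowers the mean by at most $C\sqrt{d\log(3rd)/j}=o(\sqrt d)$. Estimate (7.3) controls both the passage from the net to the ball and the term $\mathcal E_0$. Hence
$$\bar G:=\mathbb EG_k(x)\ge(1-o(1))\sqrt{2d}-Ca\sqrt{d\log r}.\tag{7.4}$$

Take $d$ so large that $j^{-1/2}\le a$. By (7.2), a shift $\varphi$ changes $\sum_{k<K}G_k(x)$ by at most
$$Ca\int_0^\infty\sum_{k<K}b(e^{-k\tau}\lambda)\,\|\varphi(\lambda,\cdot)\|_{L^2(\mathrm d\omega)}\frac{\mathrm d\lambda}\lambda\le Ca\sqrt{K/\tau}\,\|\varphi\| .$$
Here we used Cauchy–Schwarz: the sum of the $b$'s is at most $C/\tau$ and has integral at most $CK$.

Let $\mathcal N$ be an $e^{-K\tau}$-net of $B(0,2r)$ with $O_{a,d}(e^{dK\tau})$ points. By (G2) and a union bound, w.h.p. as $K\to\infty$,
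$$\sum_{k<K}G_k(x)\ge K(\bar G-Ca\sqrt d)\quad\text{for all }x\in\mathcal N.\tag{7.5}$$

**Step 3: moving a path.** Given a path $P$ and a scale $t$, put $g(x)=e^{-t}\nabla\phi_t(x)$ and
$$M(x)=H_t(x)-\Gamma g(x)g(x)^\top,\qquad V(x)=\{v:|v|=1,\ v^\top M(x)v>\eta_3(H_t(x))-1\}.$$
For $v\in V(x)$ we have $v^\top H_t(x)v\ge\Lambda(H_t(x))-1$ and $\Gamma(g\cdot v)^2\le2\|H_t(x)\|_{\rm op}+1$. Choose $\Gamma$ so large that this forces $|g\cdot v|\le a/2$ for all $x\in P$.

The set $V(x)$ is nonempty and path-connected. Indeed, $\eta_2(M)\ge\eta_3(H_t)$ by interlacing. So the eigenvectors of $M$ with eigenvalue above $\eta_3(H_t)-1$ span a space of dimension at least two. The set $V(x)$ deformation retracts onto the unit sphere of this space.

The condition $v\in V(x)$ is open in $x$. So we can cut $P$ into finitely many closed arcs, each with one vector $v$ that belongs to $V(x)$ along the whole arc. Translate each arc by $ae^{-t}v$. At each cut point $x$, join the two translates inside $x+ae^{-t}V(x)$. Every point of the new path has the form $x+ae^{-t}v$ with $x\in P$ and $v\in V(x)$.

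Start from a segment of length $2r$ centred at $0$, and perform this operation at $t=0,\tau,\dots,(K-1)\tau$. Each point $x_K$ of the final path has ancestors $x_0,\dots,x_{K-1}$, and
$$|x_K-x_k|\le\frac{ae^{-k\tau}}{1-e^{-\tau}}\le\frac2a\,e^{-k\tau}.$$
So the final path lies in $B(0,2r)$ and has diameter at least $2/a$.

Choose $x\in\mathcal N$ within $e^{-K\tau}$ of $x_K$. Then $|x_k-x|\le re^{-k\tau}$ for every $k$, and summing (7.1) gives
$$\phi_{K\tau}(x_K)-\phi_0(x_0)\ge\frac{a^2}2\sum_{k<K}(G_k(x)-2).$$
Combine this with (7.4), (7.5), Lemma 2.1 and (3.2), and let $K\to\infty$. We obtain
$$\gamma_c(d)\ge\frac{a^2}{2\tau}\Big((1-o(1))\sqrt{2d}-Ca\sqrt{d\log(3/a)}\Big).$$
Let $d\to\infty$ and then $a\to0$. Since $a^2/(2\tau)\to1$, Theorem 3 follows. ∎

## 8. Proofs of the corollaries

*Proof of Corollary 4.* Couple $\theta=(I-\Delta)^{-1/2}\mathcal W$ and $h=c_d(-\Delta)^{-d/4}\mathcal W$ through one white noise $\mathcal W$ on $\mathbb R^d$. We show that, locally uniformly,
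$$S_t(x):=\int_1^{e^{-t}}G(s)^{-1/2}\,\mathrm d\bar\theta_s(x)=\sqrt{d-2}\;h_t(x)+o(t).\tag{8.1}$$

Say that a field has *multiplier* $m$ if it equals $m(\sqrt{-\Delta})h$. Its variance is then $\int m(\lambda)^2\,\mathrm d\lambda/\lambda$. Suppose that, for $|t-t'|\le1$,
$$|m_t(\lambda)|\le C\big(e^{-|\log\lambda|/2}+e^{-|\log\lambda-t|/2}\big),\qquad|m_t(\lambda)-m_{t'}(\lambda)|\le C\big(e^{-t}\lambda|t-t'|\big)^{1/2}.\tag{8.2}$$
Integrating these bounds shows that the field with multiplier $m_t$ is negligible, with $\alpha=1/2$.

Put $\beta=(d-2)/2$, $w(\lambda)=\lambda/\sqrt{1+\lambda^2}$ and $V_t=\bar\theta_{e^{-t}}/\sqrt{G(e^{-t})}$. Let $J_\beta,I_\beta,K_\beta$ be the usual Bessel functions, and set
$$\kappa_t=\frac1{I_\beta(e^{-t})K_\beta(e^{-t})}=2\beta+O(e^{-t}).$$
By the formulas of [C2, §2.2], $G$ is a constant multiple of $K_\beta/I_\beta$, and $V_t$ has multiplier $\sqrt{\kappa_t}\,w(\lambda)J_\beta(e^{-t}\lambda)$. The Wronskian identity gives $\frac{\mathrm d}{\mathrm dt}\log G(e^{-t})=\kappa_t$. The multiplier of $V_t/\sqrt{\kappa_t}$ satisfies (8.2), so $V_t=o(t)$.

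Integration by parts gives
$$S_t=V_t-V_0+\frac12\int_0^t\kappa_uV_u\,\mathrm du .$$
Up to $o(t)$, this is the field with multiplier
$$\sqrt{2\beta}\,w(\lambda)\big(\psi(e^{-t}\lambda)-\psi(\lambda)\big),\qquad\psi(v)=\beta\int_v^\infty J_\beta(s)\frac{\mathrm ds}s .$$
On the other hand, $h_t-h_0$ has multiplier $\hat\sigma(e^{-t}\lambda)-\hat\sigma(\lambda)$, where $\sigma$ is the uniform measure on the unit sphere. Both $\psi$ and $\hat\sigma$ equal $1$ at $0$, are $\frac12$-Hölder, and are $O(v^{-1/2})$. Also $1-w(\lambda)=O(\lambda^{-2})$. So the first multiplier minus $\sqrt{2\beta}$ times the second satisfies (8.2). This proves (8.1).

For $f=c/\sqrt G$ we have $\int_1^{e^{-t}}f^2\,\mathrm dG\sim c^2(d-2)t$. By (8.1), the set of $f$-steep points equals $\mathcal T_\gamma\cap[-1,1]^d$ with $\gamma=c\sqrt{2d(d-2)}$. Now apply Theorem 1. In part (a), use paths that lie in the open cube except possibly at their endpoints. ∎

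*Proof of Corollary 5.* By Theorem 1(a), there is a path from the interior of $K_1$ to the interior of $K_2$ on which $h_t=-\gamma_ct+o(t)$ uniformly. It meets $O(e^{dt})$ of the $t$-cubes. Their union contains a polygonal path from $K_1$ to $K_2$ of length $O(e^{(d-1)t})$. By Lemmas 2.1 and 2.2,
$$D_t(K_1,K_2)\le e^{(d-1-\xi\gamma_c+o(1))t}.$$

Conversely, apply (3.2) to $-X$. Every path from $K_1$ to $K_2$ contains a point, in a fixed ball, where $X_t\ge-(\gamma_c+o(1))t$. A subpath of diameter $e^{-t}$ through that point gives
$$D_t(K_1,K_2)\ge e^{-(1+\xi\gamma_c+o(1))t}.$$
In both bounds $o(1)$ tends to zero in probability. They are equivalent to the stated bounds on $\widetilde Q_t$. ∎
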